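# Duke's theorem and Linnik's problem in every degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that packets of torus orbits attached to number fields of any fixed degree n ≥ 3 equidistribute, provided enough small primes split completely and the associated order has no very small irrational element. The result holds for every signature, every order, and every inner form of GL_n over ℚ, including compact quotients. Any zero-free half-plane for Dedekind zeta functions supplies the split primes. Together with the recently announced quasi-Riemann hypothesis, this gives Duke's theorem, and solves Linnik's problem on integer matrices with a given characteristic polynomial, for all fields without intermediate subfields.

## 1. Introduction

Eskin and Oh [EO] studied Linnik's equidistribution problem for integer points on level sets of invariant polynomials. Their method needs stabilizers generated by unipotent elements. In one of Linnik's central examples [Lin], the integer n×n matrices with a given irreducible characteristic polynomial, the stabilizer is a torus. The problem then becomes the equidistribution of *packets* of compact torus orbits, that is, of the ideal classes of orders in fields of degree n.

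Call a number field *primitive* if its only proper subfield is ℚ. To my knowledge, the best previous results are the following.

- Duke [D] settled n = 2, after Linnik and Skubenko. Benoist and Oh [BO] treated families with a fixed torus.
- Einsiedler, Lindenstrauss, Michel and Venkatesh [ELMV] settled n = 3 in the space of lattices, for fields split at a fixed place. They treated prime n assuming subconvexity.
- Khayutin [Kh] obtained entropy bounds for limit measures in general degree, for two-transitive Galois groups.
- Three 2026 preprints of OpenAI [OA1] settle totally real fields of prime degree, primitive totally real quartic fields, and maximal orders of primitive totally real sextic fields, all in the space of lattices.

The introduction of [ELMV] singles out three further problems: excluding intermediate limit measures in composite degree, treating compact quotients, and dispensing with a fixed split place. None was known to follow in general from the generalized Riemann hypothesis (GRH). We address all three.

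### Statements

Fix n ≥ 3, a central simple ℚ-algebra B of degree n, a maximal order 𝓡 ⊂ B, and an étale subalgebra E ⊂ B_∞ = B⊗ℝ of dimension n. Let B¹ be the group of elements of reduced norm one. Put
$$X=B^\times\mathbb R_{>0}\backslash B_{\mathbb A}^\times ,$$
with Haar probability measure m. For φ ∈ C_c(X), let φ^♭(x) be the average of φ over the orbit xB¹(𝔸).

A *toral datum* is a subfield F ⊂ B of degree n together with $g\in B_{\mathbb A}^\times$ such that $g_\infty^{-1}F_\infty g_\infty=E$. The image Y of $\mathbb A_F^\times g$ in X is compact and carries a natural probability measure μ. Put
$$\mathcal O=F\cap g_f\widehat{\mathcal R}g_f^{-1},\qquad D=|\operatorname{disc}\mathcal O|,\qquad \lambda=\min_{z\in\mathcal O\setminus\mathbb Z}\ \max_{\sigma:F\to\mathbb C}|\sigma z| .$$
By Minkowski's theorem, 𝒪 has a basis whose conjugates are all O(D^{1/2}), so λ ≪ D^{1/2}. If F is primitive, every z ∈ 𝒪∖ℤ generates F, and therefore
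$$D\le(2\lambda)^{n(n-1)}.\tag{1}$$

A sequence of toral data *equidistributes* if ∫(φ − φ^♭)dμ_i → 0 for all φ ∈ C_c(X). This means that no mass escapes and every limit measure is B¹(𝔸)-invariant.

**Theorem A.** *Consider toral data with D_i → ∞. Suppose there are a constant C and numbers Q_i ≥ (log D_i)² such that*

1. *at least Q_i primes up to $Q_i^C$ split completely in F_i;*
2. *$\log\lambda_i/(\log Q_i)^N\to\infty$ for every fixed N.*

*Then the sequence equidistributes.*

Theorem A uses no information about L-functions. Its first hypothesis holds for all fields as a consequence of the following statement.

> **(ZF)** There is θ < 1 such that no Dedekind zeta function vanishes in Re s > θ.

Following OpenAI's work on Dirichlet L-functions [OA2], (ZF) is proved in the October 2026 preprints of Cureton and Thorner [CT, Theorem 1.1], with θ = 31/32, and of Liu [Liu, Main theorem]. I use it as a black box and keep the dependence visible. It also follows from GRH.

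**Theorem B.** *Given (ZF), every sequence of toral data with primitive fields and D_i → ∞ equidistributes. For arbitrary fields the same holds provided $\log\lambda_i/(\log\log D_i)^N\to\infty$ for every N.*

Suppose B_∞ ≅ M_n(ℝ), and let Γ = 𝓡 ∩ B¹(ℚ). The projection of Y to $X/\widehat{\mathcal R}^\times=\Gamma\backslash \mathrm{SL}_n(\mathbb R)$ is called a *packet*. For Γ = SL_n(ℤ), it is the union of the torus orbits of all lattices in F that are locally homothetic to a given one. These orbits are weighted by volume, and 𝒪 is the multiplier ring [ELMV, §§5–6].

**Corollary C.** *Given (ZF), the following hold for every n ≥ 3.*

1. *Packets of primitive fields become uniformly distributed in Γ\SL_n(ℝ) as D → ∞. This includes Γ = SL_n(ℤ) and the cocompact lattices from division algebras.*
2. *Let Φ_i be monic irreducible integer polynomials of degree n that define primitive fields, with |disc Φ_i| → ∞. Let θ_i ∈ E ⊂ M_n(ℝ) have characteristic polynomial Φ_i. There are numbers ω_i such that*
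$$\#\{gE^\times\in\mathcal C:\ g\theta_ig^{-1}\in M_n(\mathbb Z)\}\sim\omega_i\operatorname{vol}(\mathcal C)$$
*for every compact 𝒞 ⊂ GL_n(ℝ)/E^× with positive volume and null boundary.*

**Without (ZF).** Theorem A applies to the orders ℤ[x]/(Φ) for a density-one set of monic polynomials Φ. Among polynomials of height at most H, the events "Φ has n distinct roots mod q", for primes q ≤ (log H)⁴, are nearly pairwise independent and have probability tending to 1/n!. By Chebyshev's inequality, almost all Φ satisfy hypothesis 1 with Q = (log H)³. Almost all also have Galois group S_n and |disc Φ| ≥ H, which gives hypothesis 2.

**What is not proved.** No rate is obtained. The condition λ_i → ∞ is necessary for equidistribution, and I do not treat imprimitive fields for which λ_i tends to infinity more slowly than Theorem B requires.

### Method

We use the diagonal action at a split prime p that grows with D.

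Section 3 uses the other split primes to show that a packet gives little mass to thin p-adic tubes. This adapts an idea of Bourgain–Lindenstrauss [BL] and Silberman–Venkatesh [SV] for Hecke eigenfunctions.

Section 2 shows that such tube bounds force equidistribution, uniformly in p. It is a finitary version of the high entropy method of Einsiedler and Katok [EK]. Two additional ingredients give the uniformity: a sum-product estimate, used as in [BIW], and the carries in ℤ/p². The use of a varying prime and a final spectral gap has a precedent, for semisimple orbits, in [EMMV].

Besides textbook results, we quote two theorems.

**Incidence bound** [SZ, Theorem 4]. Consider a grid in 𝔽_p² with sides of sizes a ≤ b, and N lines, where ab² ≤ N³ and aN ≪ p². The number of incidences is O(a^{3/4}b^{1/2}N^{3/4} + N).

**Spectral gap** [Oh, Theorem 1.1]. Let n ≥ 3, and consider a unitary representation of GL_n(ℚ_p) with no nonzero SL_n(ℚ_p)-fixed vector. If v is a GL_n(ℤ_p)-fixed unit vector and a = diag(p,1,…,1), then |⟨av,v⟩| ≤ 2√p/(p+1).

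## 2. Rigidity at a varying prime

Let G = GL_n(ℚ_p) and K = GL_n(ℤ_p), with vol K = 1. Let A be the diagonal subgroup and K(R) the principal congruence subgroup of level p^R. For a nonempty proper subset S ⊂ {1,…,n}, put
$$P_S(k)=\{g\in K:\ g_{ij}\equiv0 \bmod p^k\text{ for } i\in S,\ j\notin S\}.$$

In this section (X,m) is any standard probability space with a measure-preserving right G-action. Let ν be an A-invariant probability measure on X. We assume that for each compact open subgroup L, the average ν∗m_L of ν over L has a density f_L with respect to m. Put w_L = vol(L)f_L, which plays the role of the mass of xL. For L′ ⊂ L and a ∈ A,
$$w_L(x)=\sum_{g\in L/L'}w_{L'}(xg),\qquad w_{a^{-1}La}(xa)=w_L(x).\tag{2}$$

**Theorem 2.1.** *Fix n ≥ 3 and 0 < c ≤ 1. Consider a sequence of such systems with p → ∞. Suppose that for every S and every fixed N,*
$$\sup_{\log p\le k\le(\log p)^N}\nu\{w_{P_S(k)}>p^{-ck}\}\longrightarrow0.\tag{3}$$
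*Then the L¹(m)-distance from f_K to the SL_n(ℚ_p)-invariant functions tends to zero.*

Implied constants in this section depend only on n and c, and p is large.

### 2.1 Digits

Choose x with law ν. Then choose g ∈ K with ℙ(g ∈ g₀L | x) = w_L(xg₀)/w_K(x) for all open L ⊂ K. If φ ≥ 0 is invariant under an open normal subgroup L of K, then
$$\mathbb E\,\varphi(xg)=\sum_{g_0\in K/L}\int\varphi(xg_0)w_L(xg_0)\,dm=\int\varphi\,d\nu.\tag{4}$$

For open subgroups L′ ⊂ L ⊂ K, define
$$\pi(L'|L)=\frac{w_{L'}(xg)}{w_L(xg)},\qquad I(L'|L)=-\log\pi(L'|L),\qquad H(L'|L)=\mathbb E\,I(L'|L).$$
Thus π(L′|L) is the conditional probability of the coset gL′ given (x,gL). By (2) and (4), *H(L′|L) is unchanged when both groups are conjugated by an element of A*, as long as they remain in K.

**Lemma 2.2.** *Let L′ and M be open subgroups of L, and put M′ = M ∩ L′. For t > 0,*
$$\mathbb P\big(\pi(L'|L)>t\,\pi(M'|M)\big)\le1/t.$$
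*Moreover H(L′|L) ≥ H(M′|M), and*
$$\mathbb E\,|I(L'|L)-I(M'|M)|\le H(L'|L)-H(M'|M)+2.$$

*Proof.* Given (x,gM), the coset gL is known, and gL′ and gM′ determine each other. So the conditional expectation of π(L′|L)/π(M′|M) is a sum of conditional probabilities of distinct cosets of L′. It is therefore at most 1. Markov's and Jensen's inequalities give the first two claims. By the first claim, the negative part of I(L′|L) − I(M′|M) has mean at most 1, which gives the third. ∎

For nonnegative integers r_{ij} with r_{ij} ≤ r_{iu} + r_{uj}, define the group
$$K[r]=\{g\in K:\ g_{ij}\equiv\delta_{ij}\bmod p^{r_{ij}}\}.$$
Conjugation by diag(p^{t_i}) replaces r_{ij} by r_{ij} + t_i − t_j, provided these numbers are nonnegative.

A *root* is a pair α = (i,j) with i ≠ j. For 0 ≤ k ≤ R, let C_α(k,R) be the group K[r] with r_α = k and all other entries equal to R. For k < R, put
$$\pi_\alpha(k,R)=\pi\big(C_\alpha(k+1,R)\,|\,C_\alpha(k,R)\big),\qquad I_\alpha(k,R)=-\log\pi_\alpha(k,R).$$
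One should think of π_α(k,R) as the probability of the k-th p-adic digit in direction α, given the earlier digits and R digits in every other direction. By Lemma 2.2, the function h_α(R) = 𝔼I_α(0,R) ∈ [0, log p] is nonincreasing in R.

### 2.2 Choice of scales

Put δ₀ = c/(8n²). Let J be a constant depending only on n and c, to be specified in §2.5, and put N₀ = 9·100^J.

By a diagonal argument, (3) holds with N replaced by some N_p → ∞, and we may take N_p ≤ log log p. Consider the numbers $\lceil\log p\rceil^{N_0^i}$ below $(\log p)^{N_p}$. Their number tends to infinity. Since the h_α are monotone, there are two consecutive ones, s and $s^{N_0}$, with $\sum_\alpha(h_\alpha(s)-h_\alpha(s^{N_0}))=o(\log p)$. Put
$$\ell=s^2,\qquad \varepsilon=\ell^{-7},\qquad R_\tau=\ell^{\,4\cdot100^{J-\tau}}\quad(0\le\tau\le J).$$
Then log p ≤ ℓ = p^{o(1)}, the bound (3) applies to k = ℓ and k = ℓ², and
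$$h_\alpha(s)-h_\alpha(2R_0)=o(\log p)\quad\text{for every }\alpha.\tag{5}$$

**Definition.** A level k is *δ-large for α at stage τ* if $\pi_\alpha(k,R_{\tau'})\le\varepsilon^{-2}p^{-\delta}$ for some τ′ ≤ τ.

This is an event depending on (x,g). It persists when τ increases or δ decreases.

### 2.3 The tube bounds produce large levels

**Lemma 2.3.** *Let k ∈ {ℓ, ℓ²}. Form the directed graph on {1,…,n} whose edges are the roots having at least δ₀k levels in [0,k) that are δ₀-large at stage 0. With probability 1 − o(1), this graph is strongly connected.*

*Proof.* Fix S. We show that with probability 1 − o(1) some edge lies in S×S^c.

Start with all r_{ij} = 2s. Raise the entries in S×S^c by one at a time, in cyclic order, until they all equal k. This gives a decreasing chain of groups K[r] from K(2s) to K(2s) ∩ P_S(k). Let I*_{α,l} be the information I(·|·) of the step that raises r_α from l to l+1. Telescoping gives
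$$\sum_{\alpha,l}I^*_{\alpha,l}\ \ge\ I(P_S(k)|K)-I(K(2s)|K).$$
The last term is nonnegative and has mean at most 2n²s log p = o(k log p). Also ν{w_K < 1/p} ≤ 1/p, because w_K = f_K. So (3) and (4) give
$$\sum_{\alpha,l}I^*_{\alpha,l}\ge(c-o(1))\,k\log p\tag{6}$$
with probability 1 − o(1).

We compare I*_{α,l} with I_α(l,R₀), where α = (i,j). Let K[r] be the group before this step. Conjugate it first with t = −(l−2s)1_S. This makes r_α = 2s and leaves every entry at least 2s. Then conjugate with t_i = −s, t_j = s and the other t_u = 0. Now r_α = 0 and every other entry is at least s. The resulting group lies in C_α(0,s), so Lemma 2.2 gives 𝔼I*_{α,l} ≤ h_α(s).

Conjugating C_α(l,R₀) with t_i = −l gives a group containing C_α(0,2R₀). Hence 𝔼I_α(l,R₀) ≥ h_α(2R₀). Since C_α(l,R₀) ⊂ K[r], Lemma 2.2 and (5) give
$$\mathbb E\,|I^*_{\alpha,l}-I_\alpha(l,R_0)|=o(\log p),$$
uniformly in l. Together with (6), this shows that with probability 1 − o(1),
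$$\sum_{\alpha\in S\times S^c}\ \sum_{l<k}I_\alpha(l,R_0)\ge\tfrac c2\,k\log p.$$

A digit takes p values, so ℙ(I_α(l,R₀) > 2 log p) ≤ 1/p. As k = p^{o(1)}, we may assume that every term is at most 2 log p. If no root in S×S^c were an edge, the sum would be at most 3n²δ₀k log p < (c/2)k log p. ∎

### 2.4 The commutator lemma

**Lemma 2.4.** *Let i, u, j be distinct, and put α = (i,u), β = (u,j), γ = (i,j). Let 0 ≤ k,k′ ≤ ℓ³ and τ < J, and fix δ ∈ [δ₀,1]. Let 𝓛 be the event that, at stage τ, k is δ-large for α and k′ is δ-large for β.*

*Outside an event of probability O(ε), the event 𝓛 implies the following at stage τ+1.*

- *(a) If δ ≤ 2/3, then k+k′ is (6δ/5)-large for γ.*
- *(b) If δ = 2/3, then k+k′ is 1-large for γ.*
- *(c) If δ = 1, then k+k′+1 is 1-large for γ.*

*In addition:*

- *(d) If δ = 2/3 and ℙ(𝓛) → 1, then ‖f_{L′} − f_L‖₁ → 0, where L = C_γ(k+k′,R_{τ+1}) and L′ = C_γ(k+k′+1,R_{τ+1}).*

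*Proof.* Relabel so that (i,u,j) = (1,2,3). Put T = R_{τ+1} ≥ ℓ⁴ and R = R_τ = T^{100}.

**Step 1: near independence.** Let N(a,b,d) be the group K[r] with (r₁₂,r₂₃,r₁₃) = (a,b,d) and all other entries ⌊R/2⌋. We use it only when d ≤ a+b and a,b,d = O(T^{99}). The quantities
$$H_1(a,b)=H\big(N(a+T,b,a+b)\,|\,N(a,b,a+b)\big),$$
$$H_2(a,b)=H\big(N(a,b+T,a+b)\,|\,N(a,b,a+b)\big)$$
lie in [0, T log p]. Average the left side of (7) below over a,b ∈ {0,T,…,(T^{98}−1)T}. Each difference telescopes, so for some a,b,
$$\big[H_1(a,b)-H_1(a,b+T)\big]+\big[H_2(a,b)-H_2(a+T,b)\big]\le 2T^{-97}\log p\le\varepsilon^{50}.\tag{7}$$

Conjugate N(a,b,a+b) with t₁ = k−a, t₃ = b−k′ and the other coordinates zero. The resulting group N has (r₁₂,r₂₃,r₁₃) = (k,k′,k+k′), and all its other entries lie in [T,R]. The map
$$g\mapsto(p^{-k}g_{12},\ p^{-k'}g_{23},\ p^{-k-k'}g_{13})\bmod p^T$$
is a homomorphism from N onto the Heisenberg group over ℤ/p^T. This is seen before conjugation, by reducing modulo p^{⌊R/2⌋}. The group law is
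$$(\xi,\eta,\zeta)(\xi',\eta',\zeta')=(\xi+\xi',\ \eta+\eta',\ \zeta+\zeta'+\xi\eta').$$

Let ω = (x,gN). Fix a representative g₀ of each coset of N, and let (ξ,η,ζ) be the image of g₀⁻¹g. Left cosets of {η = ζ = 0} are labelled by (η,ζ). Left cosets of {ξ = ζ = 0} are labelled by (ξ,ζ−ξη). By conjugation invariance of H, (7) is therefore a bound on conditional mutual information:
$$\mathrm{MI}\big(\xi;(\eta,\zeta)\,\big|\,\omega\big)+\mathrm{MI}\big(\eta;(\xi,\zeta-\xi\eta)\,\big|\,\omega\big)\le\varepsilon^{50}.\tag{8}$$

**Step 2: near invariance.** Define three conditional laws on ℤ/p^T:

- ρ, the law of ζ given (ω,ξ,η);
- ρ_η, the law of ζ given (ω,η);
- σ_ξ, the law of ζ−ξη given (ω,ξ).

Write ρ+y for the translate of a law by y. Write ≈ when the expected ℓ¹-distance is O(ε^{25}).

By (8), the chain rule and Pinsker's inequality, ρ ≈ ρ_η and ρ ≈ σ_ξ+ξη. Likewise the conditional law of (ξ,η) is ≈ the product of its marginals. Hence ρ_η ≈ σ_ξ+ξη also holds when ξ and η are sampled independently given ω.

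Given ω, take copies ξ₁,ξ₂ of ξ and η₁,η₂ of η, independent of each other and of (ξ,η,ζ). For η′ = η₁ or η₂,
$$\rho_\eta\approx\sigma_{\xi_1}+\xi_1\eta\approx\rho_{\eta'}+\xi_1(\eta-\eta')\approx\sigma_{\xi_2}+\xi_2\eta'+\xi_1(\eta-\eta')\approx\rho_\eta+(\xi_1-\xi_2)(\eta-\eta').$$
Comparing the two choices of η′, and using ρ ≈ ρ_η, we obtain
$$\rho\approx\rho+(\xi_1-\xi_2)(\eta_1-\eta_2).\tag{9}$$

**Step 3: using largeness.** Call a value of ξ *light* if its residue class mod p has probability at most ε^{-3}p^{-δ} given ω. Define light values of η in the same way.

The group N contains C_α(k,R_{τ′}) and C_β(k′,R_{τ′}) for all τ′ ≤ τ. By Lemma 2.2, outside probability O(ε), the event 𝓛 implies that ξ and η are light. Discarding a further event of probability at most 2ε, we may assume that each is light with probability at least ε given ω.

For such ω, condition ξ₁,ξ₂,η₁,η₂ on being light, an event of probability at least ε⁴. Put U = ξ₁−ξ₂ and V = η₁−η₂. Then U and V are independent, and their reductions mod p have atoms at most ε^{-4}p^{-δ}. By (9) and Markov's inequality, after discarding probability O(ε) again,
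$$\mathbb E_{U,V}\|\rho-(\rho+UV)\|_1\le\varepsilon^{20}.\tag{10}$$

The atom bounds and (10) depend only on (ω,ξ,η). We fix a value of this triple for which they hold. Let ρ̄ be the reduction of ρ mod p.

The subgroup {ξ = η = 0} of N lies in C_γ(k+k′,T). So Lemma 2.2 shows that, outside probability 2ε,
$$\pi_\gamma(k+k',T)\le\varepsilon^{-1}\bar\rho(\zeta),\qquad \pi_\gamma(k+k'+1,T)\le\varepsilon^{-1}\frac{\rho(\zeta\bmod p^2)}{\bar\rho(\zeta)}.\tag{11}$$

**Proof of (a).** Put M = ⌊ε⁴p^δ/2⌋, and let U′,V′ be independent copies of U,V. Modulo p, each of U, V and U′V′ has atoms at most 1/M. Each law is therefore a mixture of uniform laws on M-element sets.

Apply the incidence bound with a = M, b = ⌊M^{5/4}⌋ and M² lines. This is allowed because M³ = o(p²). It gives O(M^{23/8}) incidences, and hence
$$\mathbb P(UV+U'V'\in Z)\ll M^{-1/8}\qquad\text{for all }Z\subset\mathbb F_p\text{ with }|Z|\le M^{5/4}.$$
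Apply this to the translates of Z = {y : ρ̄(y) > M^{-5/4}}, and use (10) twice. We get ρ̄(Z) ≪ ε^{20} + M^{-1/8} ≪ ε. So outside probability O(ε), (11) gives π_γ(k+k′,T) ≤ ε^{-1}M^{-5/4} ≤ p^{-6δ/5}.

**A Fourier estimate.** Let d = 1 or 2. Suppose that 𝔼|1−χ(UV)|² ≥ κ for every nontrivial character χ of ℤ/p^d. For any two laws, ‖√ρ₁−√ρ₂‖₂² ≤ ‖ρ₁−ρ₂‖₁. So (10) and Parseval's identity show that the nonconstant part of the square root of ρ mod p^d has squared norm at most ε^{20}/κ. By Cauchy–Schwarz,
$$\|(\rho\bmod p^d)-\text{uniform}\|_1\ll\varepsilon^{10}\kappa^{-1/2}.\tag{12}$$

**Proof of (b) and (d).** Let δ = 2/3 and let χ be a nontrivial character mod p. Cauchy–Schwarz and Parseval give |𝔼χ(UV)| ≤ p^{1/2}ε^{-4}p^{-2/3} = o(1). By (12), ρ̄ is within O(ε^{10}) of uniform. Thus ρ̄(ζ) ≤ 2/p outside probability O(ε), and (11) gives (b).

If ℙ(𝓛) → 1, the expected distance from ρ̄ to uniform tends to zero. By convexity, the same holds for the law of gL′ given (x,gL). By (4), this last expected distance equals ‖f_{L′}−f_L‖₁. This proves (d).

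**Proof of (c).** Put M = ε^{-4}, so that U and V have atoms at most M/p modulo p. Write e(t) = e^{2πit}. For v ∈ ℤ/p², let
$$\Delta(v)=\big(\mathbb E\,|1-e(vU/p^2)|^2\big)^{1/2}.$$
Then Δ(v±v′) ≤ Δ(v)+Δ(v′). If v is a nonzero multiple of p, then vU/p² is at distance at least 1/(8M) from ℤ with probability at least 1/2. So Δ(v) ≫ 1/M for such v.

Fix a nonzero z ∈ ℤ/p², and put κ = 𝔼Δ(zV)² = 𝔼|1−e(zUV/p²)|². The set 𝒱 = {v : Δ(zv) ≤ 2√κ} contains V with probability at least 3/4. It therefore meets at least 3p/(4M) residue classes mod p.

If p divides z, choosing a unit v ∈ 𝒱 gives √κ ≫ 1/M.

If z is a unit, the Cauchy–Davenport theorem shows that sums of O(M) elements of z𝒱 cover all classes mod p. So every y ∈ ℤ/p has a lift v_y ∈ ℤ/p² with Δ(v_y) ≪ M√κ. The carries v_y+v₁−v_{y+1} are multiples of p, and their sum over y is pv₁ ≠ 0. One of them is therefore nonzero, and M√κ ≫ 1/M.

In both cases κ ≫ M^{-4} = ε^{16}. By (12), ρ mod p² is within O(ε²) of uniform. Outside probability O(ε) we then have ρ(ζ mod p²) ≤ 2/p² and ρ̄(ζ) ≥ 1/(2p). Now (11) gives (c). ∎

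### 2.5 A common level for all roots

**Lemma 2.5.** *If J is large enough in terms of n and c, there is a nonrandom level k_* = O(ℓ²) which, with probability 1 − o(1), is 1-large for every root at stage J−1.*

*Proof.* We use boundedly many stages and values of δ. There are O(ℓ⁶) pairs (k,k′), and ε = ℓ^{-7}. So with probability 1 − o(1), the conclusions of Lemma 2.3 and all the implications (a), (b), (c) hold simultaneously. We argue deterministically on this event. Each successive use of a rule costs one stage.

Let k ∈ {ℓ,ℓ²}. For a root (i,j), apply (a) along a simple directed path from i to j. This produces at least δ₀k levels in [0,nk] that are δ₀-large for (i,j).

Since n ≥ 3, every root can serve as γ in Lemma 2.4. Apply (a) to all roots repeatedly until the exponent reaches 2/3, and then apply (b). A sumset is at least as large as either summand. Combining the results for k = ℓ and k = ℓ², we obtain for every α a set Λ_α of 1-large levels with
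$$\Lambda_\alpha\subset[0,C_0\ell^2],\qquad|\Lambda_\alpha|\ge\delta_0\ell^2,\qquad\min\Lambda_\alpha\le C_0\ell,$$
where the integer C₀ depends only on n and c.

Fix α = (i,j) and a third index u. Put Z = Λ_{(j,u)}+Λ_{(u,j)}+{0,1}. If k is 1-large for α, then by (b) and (c) so is every element of k+Z, two stages later.

Let Z₀ = Z − min Z and d = max Z₀. Then δ₀ℓ² ≤ d ≤ (2C₀+1)ℓ². The image of Z₀ in ℤ/d contains 0 and 1 and has at least δ₀ℓ² elements. By Kneser's theorem, its h-fold sumset either is all of ℤ/d or has at least hδ₀ℓ²/2 elements. So the sumset h₀Z₀ covers ℤ/d for some h₀ depending only on n and c.

Since 0,d ∈ Z₀, the sumset hZ₀ contains every integer in [h₀d,(h−h₀)d]. Put C₁ = h₀(2C₀+1)+1 and k_* = C₁ℓ², and fix h with (h−h₀)δ₀ ≥ C₁. As min Λ_α + h·min Z = O(ℓ), we have k_* ∈ min Λ_α + hZ. Thus k_* is 1-large for α.

All levels used are O(ℓ²), hence at most ℓ³. The number of stages is bounded in terms of n and c alone, and we take J to exceed this bound. ∎

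### 2.6 Proof of Theorem 2.1

Fix a root γ = (i,j). By Lemma 2.5, part (d) of Lemma 2.4 applies with k = k′ = k_* and τ = J−1. Conjugate the resulting pair of groups with t_i = −2k_*. By (2) we get L′ ⊂ L with ‖f_{L′}−f_L‖₁ → 0, where L′ ⊂ K(1) and L contains the root subgroup U_γ(ℤ_p).

So f_{L′} is invariant under U_γ(ℤ_p), uniformly up to o(1) in L¹. Averaging over the normal subgroup K(1) gives the same for f_{K(1)}. This function is also invariant under A∩K. Every element of GL_n(𝔽_p) is a product of a diagonal matrix and O(n²) elementary matrices. Hence ‖f_{K(1)}−f_K‖₁ → 0. By averaging again, ‖f_M−f_K‖₁ → 0 for any group M with K(1) ⊂ M ⊂ K.

Let a = diag(p,1,…,1). Both M = K∩aKa⁻¹ and a⁻¹Ma lie between K(1) and K. So (2) gives ‖f_K(·a)−f_K‖₁ → 0. The K-fixed unit vector v = √f_K therefore satisfies ‖av−v‖₂ → 0.

Write v = v₀+v₁, where v₀ is the projection to the SL_n(ℚ_p)-fixed vectors. The spectral gap gives
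$$\|av-v\|_2^2\ge\Big(2-\frac{4\sqrt p}{p+1}\Big)\|v_1\|_2^2 .$$
So ‖v₁‖₂ → 0, and ‖f_K−v₀²‖₁ → 0. ∎

## 3. Packets give little mass to tubes

We return to the sequence in Theorem A and drop the index i. Fix a compact neighbourhood Ω = Ω_∞×∏_qΩ_q of the identity in $B_{\mathbb A}^\times/\mathbb R_{>0}$. Here Ω_q is an open subgroup of 𝓡_q^×, equal to it for almost all q. Implied constants may now depend on B, 𝓡, E, C and Ω.

### 3.1 Set-up

Only O(log D) = O(Q^{1/2}) primes divide D. Among the split primes up to Q^C that do not divide D, let p be the largest, and let 𝒬 be the set of the others. Then
$$|\mathcal Q|\ge Q/2,\qquad Q/2\le p\le Q^C.$$
For each q ∈ 𝒬 fix one prime ideal 𝔮 of 𝒪 above q. It is invertible, and 𝒪/𝔮 = 𝔽_q. Left multiplication by an idele that is a uniformizer at 𝔮 and 1 elsewhere defines a μ-preserving map y ↦ 𝔮y of Y.

Since 𝒪_p ≅ ℤ_pⁿ, we can identify 𝓡_p with M_n(ℤ_p) so that $g_p^{-1}\mathcal O_pg_p$ is the diagonal subring. Then μ is A-invariant. For large p we have Ω = Ω^p×K, where Ω^p is the product of the factors away from p.

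Let ν be the average of the right translates of μ by Ω^p. It is A-invariant, and it has densities as in §2, with
$$w_L(x)=\frac1{\operatorname{vol}\Omega}\int_Y\#\{v\in\Omega^pL:\ yv=x\}\,d\mu(y).\tag{13}$$

Fix a submultiplicative Euclidean norm on B_∞. For $h\in B_{\mathbb A}^\times$, put
$$M_h=B\cap h_f\widehat{\mathcal R},\qquad \mathcal R_h=B\cap h_f\widehat{\mathcal R}h_f^{-1}.$$
Then M_h is a left 𝓡_h-module and a right 𝓡-module. Give M_h the norm |v| = ‖h_∞⁻¹v‖, scaling h_∞ so that the covolume is 1. Give 𝓡_h the norm ‖z‖_h = ‖h_∞⁻¹zh_∞‖. Its covolume is independent of h. Up to isometry, both lattices depend only on the point [h] ∈ X.

If $h\in\mathbb A_F^\times g$, then F∩𝓡_h = 𝒪, and ‖z‖_h ≍ max_σ|σz| for z ∈ F.

We will twice use the fact that
$$FvB=B\qquad\text{for every nonzero }v\in B.\tag{14}$$
Indeed, B has dimension n over F, so it is a simple module over F⊗B^{op} ≅ M_n(F).

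### 3.2 The cusp

**Lemma 3.1.** *For y = [h] ∈ Y outside a set of μ-measure o(1), all successive minima of 𝓡_h lie between p^{-O(1)} and p^{O(1)}.*

*Proof.* We use a height function in the style of [EMM]. Consider primitive right 𝓡-submodules W ⊂ M_h of rank d, where 0 < d < n². Write |W| for the covolume, and put
$$u_W=\frac{-\log|W|}{d(n^2-d)},\qquad u(y)=\max\big(0,\max_Wu_W\big).$$

Passing from y to 𝔮y replaces M_h by the sublattice 𝔮M_h, of index qⁿ, and multiplies the norm by q^{-1/n}. It replaces W by W∩𝔮M_h, and multiplies its covolume by
$$[W:W\cap\mathfrak qM_h]\,q^{-d/n}\in[q^{-n},q^n].\tag{15}$$
In particular |u(𝔮y)−u(y)| ≤ n log q.

Put t = 2n log p and u₀ = n⁴t. Suppose u(y) > u₀, and call W *extremal* if u_W ≥ u(y)−t.

There is at most one extremal W of each rank. Indeed, if W ≠ W′ both have rank d, their intersection and saturated sum have ranks d∓j with j ≥ 1. The inequality |W∩W′||W+W′| ≤ |W||W′| then gives
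$$2(u(y)-t)\,d(n^2-d)\le u(y)\big(2d(n^2-d)-2j^2\big),$$
which contradicts u(y) > u₀.

An extremal W has |W| ≤ 1, so it contains a nonzero v with |v| ≪ 1. By (14), 𝒪v𝓡 has finite index in M_h. This index is D^{O(1)}, because 𝒪v𝓡 is generated by vectors of norm O(D^{1/2}). Call q *exceptional for y* if it divides one of these indices, with one v chosen for each extremal W. There are O(log D) exceptional primes.

If q is not exceptional, then 𝒪 = ℤ+𝔮 gives W+𝔮M_h = M_h for each extremal W. So the index in (15) is qⁿ. The maximum defining u(𝔮y) comes from a module that is extremal for y. Hence
$$u(\mathfrak qy)\le u(y)-n^{-3}\log q .$$

Put ũ = max(u,2u₀), a bounded function on Y. The function (ũ(𝔮y)−ũ(y))/log q has integral zero and is at most n. It vanishes when u(y) ≤ u₀. When u(y) > u₀ and q is not exceptional, it is nonpositive, and it is at most −n^{-3} if also u(y) > 3u₀. Summing over q ∈ 𝒬 gives
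$$\mu\{u>3u_0\}\ll\frac{\log D}{|\mathcal Q|}=o(1).$$

Finally suppose u(y) ≤ 3u₀. For nonzero v ∈ M_h, the module v𝓡 has some rank d ≥ 1 and covolume O(|v|^d). Hence |v| ≥ p^{-O(1)}. By Minkowski's theorem, M_h has a basis of norm at most p^{O(1)}. A nonzero z ∈ 𝓡_h sends some basis vector to a nonzero vector, so ‖z‖_h ≥ p^{-O(1)}. Minkowski's theorem now bounds all the successive minima of 𝓡_h. ∎

### 3.3 Tubes

**Proposition 3.2.** *The measures ν satisfy (3) for some fixed c > 0.*

*Proof.* Let e_S be the diagonal idempotent of S, and let
$$L=\{v\in K:\ ve_S\equiv e_Sv\bmod p^k\}.$$
This group is conjugate to P_S(2k) under A. By (2), it suffices to find a fixed c′ > 0 such that, for each fixed N, we have w_L ≤ p^{-c′k} outside a set of ν-measure o(1), uniformly for (log p)/3 ≤ k ≤ (log p)^N. In this range, hypothesis 2 of Theorem A gives
$$p^{k}=\lambda^{o(1)}.\tag{16}$$

Let x ∈ y′Ω^p, where y′ satisfies the conclusion of Lemma 3.1. Such x have ν-measure 1 − o(1). Put Σ = Y∩x(Ω^pL)⁻¹. The conclusion of Lemma 3.1 then also holds at x and at every point of Σ.

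Two elements v counted in (13) differ by an element of the stabilizer of x lying in Ω⁻¹Ω. Such elements come from units of bounded norm in the order attached to x, and there are p^{O(1)} of these. Hence
$$w_L(x)\le p^{O(1)}\mu(\Sigma).\tag{17}$$

Let r = ⌊c₁k⌋, where c₁ > 0 is a small constant chosen below. Take r disjoint blocks in 𝒬, each of size b = ⌊Q^{3/4}⌋. Let 𝓕 be the set of the b^r products 𝔮₁⋯𝔮_r with one prime from each block. By invariance of μ,
$$b^r\mu(\Sigma)=\int_Y\#\{\mathfrak b\in\mathcal F:\ \mathfrak by\in\Sigma\}\,d\mu(y).\tag{18}$$
We show that the integrand is at most (O(log D))^r.

**Step 1: returns give rational elements.** Fix y and 𝔟₀ ∈ 𝓕 with 𝔟₀y ∈ Σ. Write 𝔟₀y = [h] with $h\in\mathbb A_F^\times g$. Suppose also that 𝔟y ∈ Σ, and let ϖ be the idele of 𝔟𝔟₀⁻¹. Modulo ℝ_{>0},
$$\varpi h=\gamma_{\mathfrak b}\,h\,v\qquad\text{for some }\gamma_{\mathfrak b}\in B^\times,\ v\in\Omega^p(\Omega^p)^{-1}L .$$
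Reading this equation at each place gives three facts.

- At every prime q, we have $\gamma_{\mathfrak b}\in\varpi_q\mathcal R_{h,q}^\times$. So N(𝔟₀)γ_𝔟 ∈ 𝓡_h, and Nrd γ_𝔟 = ±N𝔟/N𝔟₀.
- At infinity, ‖γ_𝔟‖_h ≪ |Nrd γ_𝔟|^{1/n} ≤ p^r.
- At p, the element γ_𝔟 commutes with e = h_pe_Sh_p⁻¹ modulo p^k𝓡_{h,p}.

**Step 2: a common commuting element.** Consider the linear system
$$[z,\ N(\mathfrak b_0)\gamma_{\mathfrak b}]=0\qquad\text{for all }\mathfrak b\in\mathcal F\text{ with }\mathfrak by\in\Sigma,$$
in the unknown z ∈ 𝓡_h. In a reduced basis of 𝓡_h, its coefficients are integers of size p^{O(r)}.

Modulo p^k it has the solutions 1 and e, which are linearly independent mod p. So all its minors of size n²−1 are divisible by p^k. For c₁ small enough these minors are smaller than p^k in absolute value, so they vanish.

The solution space therefore has dimension at least 2. By Cramer's rule there is a solution z ∈ 𝓡_h∖ℤ with ‖z‖_h ≤ p^{O(r)}. By (16) and the definition of λ, we have z ∉ F.

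**Step 3: few primes can occur.** The field F is its own centralizer in B. So z′ = [z,θ] is nonzero for some θ in a reduced basis of 𝒪. By (14) and (16), the lattice 𝒪z′𝓡_h has finite index at most D^{O(1)} in 𝓡_h.

Suppose that 𝔟y ∈ Σ and that 𝔮 divides 𝔟 but not 𝔟₀. Then γ_𝔟𝓡_{h,q} = 𝔮𝓡_{h,q}. Since z commutes with γ_𝔟, we get z𝔮𝓡_{h,q} ⊂ 𝔮𝓡_{h,q}. Write θ = a+θ′ with a ∈ ℤ and θ′ ∈ 𝔮. Then
$$z'=z\theta'-\theta'z\in\mathfrak q\mathcal R_{h,q}.$$
So q divides the index of 𝒪z′𝓡_h. There are only O(log D) such q, which proves the bound on the integrand.

Since log D ≤ Q^{1/2}, (18) now gives
$$\mu(\Sigma)\le\big(O(\log D)/b\big)^r\le Q^{-r/5}\le p^{-r/(5C)}.$$
As k → ∞, (17) gives w_L(x) ≤ p^{-c′k} with c′ = c₁/(10C). This constant does not depend on N. ∎

## 4. Proofs of the main results

**Proof of Theorem A.** By Proposition 3.2 and Theorem 2.1, the density f_K is within o(1) in L¹ of an SL_n(ℚ_p)-invariant function on X.

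Every such function is B¹(𝔸)-invariant. To see this, note that SL_n(ℚ_p) is normal in $B_{\mathbb A}^\times$, so by convolution we may assume the function is continuous. Its lift to $B_{\mathbb A}^\times$ is then left-invariant under B¹(ℚ)B¹(ℚ_p). This subgroup is dense in the normal subgroup B¹(𝔸), by strong approximation.

Let φ ∈ C_c(X). The function φ−φ^♭ is bounded and orthogonal to all B¹(𝔸)-invariant functions. Hence ∫(φ−φ^♭)f_K dm → 0. The measure f_K m is the average of the translates of μ by Ω, so
$$\limsup\Big|\int(\varphi-\varphi^\flat)\,d\mu\Big|\le2\sup_{x\in X,\ v\in\Omega}|\varphi(xv)-\varphi(x)|.$$
The right side tends to zero as Ω shrinks. ∎

**Proof of Theorem B.** We may assume θ ≥ 1/2. The Galois closure of F has degree at most n! and log-discriminant O(log D). Fix a nonzero smooth ψ ≥ 0 supported in [1/2,1]. The explicit formula for the Galois closure, together with (ZF), gives
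$$\sum_{\mathfrak P,\ j\ge1}(\log N\mathfrak P)\,\psi(N\mathfrak P^j/x)=x\int\psi+O(x^\theta\log D).$$
Terms for which $N\mathfrak P^j$ is not prime contribute O(√x log x). The remaining terms above ramified primes contribute O(log D). All other terms lie above completely split primes. (See [FSW] for a general Chebotarev theorem under (ZF).)

Take Q = (log D)², C = 1/(1−θ) ≥ 2 and x = Q^C. All the errors are o(x), so there are ≫ x/log x split primes up to x. This exceeds Q for large D, which gives hypothesis 1 of Theorem A. Hypothesis 2 is the stated condition on λ. For primitive fields it follows from (1). ∎

**Proof of Corollary C.** For part 1, take φ invariant under $\widehat{\mathcal R}^\times$. We have $\operatorname{Nrd}\widehat{\mathcal R}^\times=\widehat{\mathbb Z}^\times$ and Nrd B^× = ℚ^×, so φ^♭ is the constant ∫φ dm. Theorem B gives the claim.

For part 2, the set {g : gθ_ig⁻¹ ∈ M_n(ℤ)} projects to a finite union 𝒴_i of compact E^×-orbits in GL_n(ℤ)ℝ_{>0}\GL_n(ℝ). By the Latimer–MacDuffee correspondence, these orbits correspond to the classes of ℤ[θ_i]-stable lattices in ℚ(θ_i). So 𝒴_i is a disjoint union of packets whose orders contain ℤ[θ_i].

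The packet of ℤ[θ_i] itself equidistributes, by part 1. Its orbits have positive codimension, so its volume tends to infinity. On the other hand, there are only finitely many packets with discriminant below any fixed bound. These therefore carry a proportion o(1) of the volume of 𝒴_i. Part 1 now shows that 𝒴_i, with its normalized volume, equidistributes.

Lift these normalized measures to GL_n(ℝ)/ℝ_{>0}. The lifts are right E^×-invariant and converge vaguely to Haar measure. Passing to the quotient by E^×, the suitably normalized counting measures on the integer points converge vaguely to the invariant measure on GL_n(ℝ)/E^×. This is the duality used in [EO, §2], and it proves part 2. ∎
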